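\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Lattice Points]{On lattice points in large convex bodies:\\ a proof by differencing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Guo's bound for the lattice point remainder of a smooth convex body in $\R^d$ $(d\ge 3)$ with nonzero Gaussian curvature. The proof yields a smaller exponent in every dimension.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $\cB\subset\R^d$ $(d\ge 3)$ be a compact convex body with the origin in its interior, bounded by a $C^\infty$ hypersurface whose Gaussian curvature never vanishes. The lattice point problem asks for which numbers $\lambda(d)$ the remainder
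\[
P_{\cB}(t)=\#(t\cB\cap\Z^d)-\mathrm{vol}(\cB)t^d \qquad (t\ge 1)
\]
is $O(t^{d-2+\lambda(d)})$.

One expects that every $\lambda(d)>0$ will do, and also $\lambda(d)=0$ if $d\ge5$. For ellipsoids the latter was proved by Bentkus and G\"otze \cite{BG} when $d\ge 9$ and by G\"otze \cite{Gotze} when $d\ge5$.

For general bodies, the first exponent was Hlawka's $\frac{2}{d+1}$ \cite{Hlawka}. Kr\"atzel and Nowak \cite{KN1,KN2} lowered it by van der Corput's method, to $\frac{3}{2d}+\varepsilon$ if $d\ge7$. M\"uller \cite{Muller} worked with $d$-dimensional exponential sums and reached $\frac{20}{43}+\varepsilon$ for $d=3$, $\frac{6}{17}+\varepsilon$ for $d=4$, and $\frac{d+4}{d^2+d+2}+\varepsilon$ for $d\ge5$.

Guo \cite[Theorem 1.1]{Guo} then obtained the exponent
\[
\beta(d)=\frac{d^2+3d+8}{d^3+d^2+5d+4}\quad(d\ge4),\qquad \beta(3)=\frac{73}{158},
\]
which the recent survey \cite{Schlie} still lists as the sharpest known. His proof alternates differencing (the A-process) with Poisson summation and stationary phase (the B-process), in the order ABAB, or AABAB if $d=3$. It requires uniform control of the critical points, a nonvanishing determinant for the transformed phase, and specially constructed sublattices of $\Z^d$.

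Our observation is that none of this is needed. M\"uller and Guo difference along selected directions, so that the new phase has a nonsingular Hessian. But the Hessian has rank at least $2$ for \emph{every} direction, and rank at least $d-1$ for directions close to the radial one. We may therefore use as shifts all the lattice points of a long cylinder with radial axis. A cylinder contains far more shifts than a line, and this gain outweighs the loss of rank. It gives the following result.

\begin{theorem}\label{main}
For every body $\cB$ as above, $P_{\cB}(t)=O(t^{d-2+\gamma(d)})$, where
\[
\gamma(d)=\begin{cases}
\dfrac{6d+2}{d^3-d^2+7d+1} & \text{for $d\ge4$},\\[2ex]
16/35 & \text{for $d=3$},
\end{cases}
\]
and the implicit constant depends only on $\cB$. In particular, $P_{\cB}(t)=O(t^{d-2+\beta(d)})$.
\end{theorem}

The last assertion holds because $\gamma(d)<\beta(d)$. Indeed $16/35<73/158$, and for $d\ge 4$ the numerator of $\beta(d)-\gamma(d)$ is
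\[
d^4(d-4)+d(4d^2-18d+25)>0.
\]
As $d\to\infty$ we have $\gamma(d)\sim 6/d^2$, whereas $\beta(d)\sim 1/d$.

The reduction to exponential sums is the standard one, and we arrange it as in \cite{Guo}. The use of homogeneity to control radial derivatives, and of one more differencing when $d=3$, comes from \cite{Muller,Guo}. Estimating cubic sums through the rank of the Hessian goes back to Davenport \cite{Davenport}, and Heath-Brown \cite{HB} used van der Corput differencing over a box with one long side in his work on cubic forms. What we add is the rank bound for all directions (Lemma \ref{rank}) and its use in Proposition \ref{third}.

No result of \cite{Muller} or \cite{Guo} is assumed. Besides Poisson summation and integration by parts, we quote two textbook facts, both also used in \cite{Guo}: the description of the Hessian of the support function, and the expansion \eqref{fourier} of $\hat\chi_{\cB}$. For lower bounds, mean values and the planar problem, see the survey \cite{IKKN}.

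\medskip

{\it Notation:} We put $e(x)=\exp(2\pi ix)$, and $e_1,\dots,e_d$ is the standard basis. Both $f\lesssim g$ and $f=O(g)$ mean $|f|\le Cg$, and $f\asymp g$ means $f\lesssim g\lesssim f$. A \emph{$k$-form} is a real symmetric $k$-linear form $A$ on $\R^d$. Its norm $\|A\|$ is the maximum of $|A[u_1,\dots,u_k]|$ over unit vectors, and $A[u]$ is the $(k-1)$-form obtained by setting one argument equal to $u$. We identify $1$-forms with vectors and $2$-forms with symmetric matrices. The $k$th derivative $D^kF(x)$ is a $k$-form.

\medskip

{\it Structure of the paper:} Section \ref{sums} contains the estimates of exponential sums, Section \ref{ranks} checks their hypotheses for the support function, and Section \ref{mainproof} completes the proof of Theorem \ref{main}. The appendix, which that proof does not use, shows that the method also recovers Guo's general estimate of exponential sums.

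\section{Estimates of Exponential Sums}\label{sums}

Let $\Omega\subset\{|x|<c_0\}$ be open and convex, let $G\in C_0^\infty(\Omega)$ be complex-valued, and let $F\in C^\infty(\Omega)$ be real-valued. For $T>0$ and $M\ge1$ we study the normalized sum
\[
E=E(T,M;G,F)=M^{-d}\Big|\sum_{m\in\Z^d}G\Big(\frac mM\Big)e\Big(TF\Big(\frac mM\Big)\Big)\Big|.
\]
Given a $k$-form $A$ and $\eta>0$, we say that $F$ is of \emph{type} $(A,\eta)$ if
\[
\|D^kF(x)-A\|\le\eta\qquad\text{for all $x\in\Omega$}.
\]
In this section implicit constants may depend on $d$, $c_0$, $\eta$, and upper bounds for finitely many derivatives of $G$ and $F$ on $\Omega$. They do not depend on $T$, $M$ or $\Omega$. The trivial bound is $E\lesssim1$.

For $h\in\Z^d\setminus\{0\}$, put $u=h/|h|$. On the convex set $\Omega\cap(\Omega-h/M)$ define
\begin{gather*}
G_h(x)=G\Big(x+\frac hM\Big)\overline{G(x)},\\
F_h(x)=\frac M{|h|}\Big(F\Big(x+\frac hM\Big)-F(x)\Big)=\int_0^1DF\Big(x+\frac{sh}M\Big)[u]\,ds,
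\end{gather*}
and set $E_h=E(T|h|/M,M;G_h,F_h)$. The derivatives of $G_h$ and $F_h$ are bounded uniformly in $h$ and $M$. Differentiating under the integral sign also shows that, for $k\ge2$,
\begin{equation}\label{inherit}
F\text{ is of type }(A,\eta)\ \Longrightarrow\ F_h\text{ is of type }(A[u],\eta).
\end{equation}

We begin with two classical lemmas: the Weyl--van der Corput inequality and the first derivative test.

\begin{lemma}\label{weyl}
If $\cA\subset\Z^d$ is nonempty and has diameter $O(M)$, then
\[
E^2\lesssim\frac1{\#\cA}\Big(1+\sum_{0\ne h\in\cA-\cA}E_h\Big).
\]
\end{lemma}

\begin{proof}
Let $f(m)=G(m/M)e(TF(m/M))$. We have
\[
\#\cA\sum_m f(m)=\sum_m\sum_{a\in\cA}f(m+a),
\]
and only $O(M^d)$ values of $m$ contribute on the right. By the Cauchy--Schwarz inequality,
\[
(\#\cA)^2E^2\lesssim M^{-d}\sum_{a,a'\in\cA}\Big|\sum_m f(m+a-a')\overline{f(m)}\Big|.
\]
The modulus of the inner sum is $O(M^d)$ if $a=a'$, and is $M^dE_{a-a'}$ otherwise. Each difference occurs at most $\#\cA$ times.
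\end{proof}

\begin{lemma}\label{first}
If $\eta\le|DF|\le M/(2T)$ on $\Omega$, then $E\lesssim(1+T)^{-d-1}$.
\end{lemma}

\begin{proof}
We may assume that $\Omega\ne\emptyset$ and $T\ge1$, so that $1\le T\lesssim M$. By Poisson summation,
\[
E\le\sum_{p\in\Z^d}\Big|\int G(x)e(TF(x)-Mp\cdot x)\,dx\Big|.
\]
If $\Phi$ has bounded derivatives and $|D\Phi|\gtrsim1$ on $\Omega$, then $d+1$ integrations by parts give $\int G\,e(\tau\Phi)\lesssim\tau^{-d-1}$ for $\tau\ge1$ (see \cite[Theorem 7.7.1]{Hormander}). For $p=0$ we take $\tau=T$ and $\Phi=F$. For $p\ne0$ we take $\tau=M|p|$ and $\Phi=(TF-Mp\cdot x)/\tau$, for which $|D\Phi|\ge1/2$. Summing over $p$ gives $E\lesssim T^{-d-1}+M^{-d-1}\lesssim T^{-d-1}$.
\end{proof}

Each of the next three estimates follows from the preceding one by a single application of Lemma \ref{weyl}. To measure the rank of a $d\times d$ matrix $A$, put
\[
s_r(A)=\max_V\ \min_{u\in V,\ |u|=1}|Au|\qquad(1\le r\le d),
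\]
where $V$ runs over the subspaces spanned by $r$ of the vectors $e_1,\dots,e_d$. The function $s_r$ is continuous and even. It is positive exactly when $A$ has $r$ independent columns, that is, when $\operatorname{rank}A\ge r$.

\begin{proposition}[Estimate by second derivatives]\label{second}
If $F$ is of type $(A,\eta)$ for a $2$-form $A$ with $s_r(A)\ge2\eta$, then
\[
E\lesssim\Big(\frac T{M^2}+\frac1T\Big)^{r/2}.
\]
\end{proposition}

\begin{proof}
Let $V$ attain the maximum in $s_r(A)$. Put $N=cM^2/(T+M)\le cM$, where $c>0$ is a small constant, and take $\cA=\{a\in\Z^d\cap V:|a|\le N\}$. Then $\#\cA\gtrsim N^r$, even if $N<1$.

Let $0\ne h\in\cA-\cA$. By \eqref{inherit}, $|DF_h|\ge|Au|-\eta\ge\eta$. Moreover $|DF_h|\lesssim1$ and $T|h|/M\le2cM$. So Lemma \ref{first} applies to $E_h$ if $c$ is small enough, and Lemma \ref{weyl} gives
\[
E^2\lesssim N^{-r}\sum_{h\in\Z^d\cap V}\Big(1+\frac{T|h|}M\Big)^{-d-1}
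\lesssim N^{-r}\Big(1+\frac MT\Big)^r
\lesssim\Big(\frac T{M^2}+\frac1T\Big)^r.\qedhere
\]
\end{proof}

Call a $3$-form $A$ \emph{good} if $\operatorname{rank}A[u]\ge2$ for every unit vector $u$, and $\operatorname{rank}A[v]\ge d-1$ for some unit vector $v$. This says that $\min_{|u|=1}s_2(A[u])$ and $\max_{|v|=1}s_{d-1}(A[v])$ are positive, so the good forms make up an open set.

\begin{proposition}[Estimate by third derivatives]\label{third}
For every good $3$-form $A$ there is an $\eta>0$ such that, if $F$ is of type $(A,\eta)$, then
\[
E\lesssim\Big(\frac T{M^3}+\frac MT\Big)^{\sigma},\qquad\text{where }\sigma=\frac{d(d-1)}{(d+1)^2}.
\]
\end{proposition}

\begin{proof}
Let $v$ be as in the definition. Choose $\eta$ so small that $s_2(A[u])\ge2\eta$ for all unit vectors $u$, and $s_{d-1}(A[u])\ge2\eta$ for those within distance $\eta$ of the line $\R v$. Put $\mu=T/M^3+M/T$. Then $\mu\ge1/M$, and we may assume $\mu\le1$. Since $|h|\ge1$, Proposition \ref{second} and \eqref{inherit} give
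\begin{equation}\label{two}
E_h\lesssim\begin{cases}
\mu|h| & \text{for every $h\ne0$},\\
(\mu|h|)^{(d-1)/2} & \text{if also $\operatorname{dist}(h,\R v)\le\eta|h|$}.
\end{cases}
\end{equation}

For $1\le K\le L\le M$, let $\cA$ consist of the lattice points within distance $dK$ of the segment $[0,Lv]$. The unit cubes centered at these points cover the $K$-neighborhood of the segment, so $\#\cA\gtrsim LK^{d-1}$. The set $\cA-\cA$ lies within distance $2dK$ of $[-Lv,Lv]$, so it has $O(LK^{d-1})$ elements, all of length $O(L)$.

The second bound in \eqref{two} applies to those elements with $|h|\ge2dK/\eta$. For the remaining $O(K^d)$ nonzero elements, the first bound gives $E_h\lesssim\mu K$. By Lemma \ref{weyl},
\[
E^2\lesssim\frac{1+\mu K^{d+1}}{LK^{d-1}}+(\mu L)^{(d-1)/2}.
\]
Now take $K=\mu^{-1/(d+1)}$ and $L=\mu^{-(d-1)^2/(d+1)^2}$. Since $d\ge3$, we have $1\le K\le L\le1/\mu\le M$. Both terms on the right are then $O(\mu^{2\sigma})$.
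\end{proof}

The last estimate is needed only in dimension three, where $\sigma=3/8$.

\begin{proposition}[Estimate by fourth derivatives]\label{fourth}
Let $d=3$, and let $A$ be a $4$-form such that $A[v]$ is good for some unit vector $v$. There is an $\eta>0$ such that, if $F$ is of type $(A,\eta)$, then
\[
E\lesssim\Big(\frac T{M^4}\Big)^{3/22}+\Big(\frac{M^2}T\Big)^{3/16}.
\]
Here the implicit constant may also depend on $A$.
\end{proposition}

\begin{proof}
By openness we may take $v=w/|w|$ with $w\in\Z^3\setminus\{0\}$. Choose $\eta$ so that Proposition \ref{third} holds for both forms $\pm A[v]$. In view of the trivial bound we may assume $M^2\le T\le M^4$, so that $N=(M^4/T)^{3/11}$ lies in $[1,M]$. Apply Lemma \ref{weyl} with $\cA=\{nw:n\in\Z,\ 0\le n\le N\}$, and bound each $E_h$ by \eqref{inherit} and Proposition \ref{third}. This gives
\[
E^2\lesssim\frac1N+\Big(\frac{TN}{M^4}+\frac{M^2}T\Big)^{3/8}
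\lesssim\Big(\frac T{M^4}\Big)^{3/11}+\Big(\frac{M^2}T\Big)^{3/8}.\qedhere
\]
\end{proof}

\section{Ranks of $d\times d$ matrices}\label{ranks}

Let $H(\xi)=\sup_{x\in\cB}\xi\cdot x$ be the support function of $\cB$. It is positively homogeneous of degree $1$. Under our hypotheses it is smooth on $\R^d\setminus\{0\}$, and $D^2H(\xi)$ is positive semidefinite with kernel $\R\xi$. (Its other eigenvalues are the principal radii of curvature divided by $|\xi|$; see \cite[Section 2.5]{Schneider}.)

\begin{lemma}\label{rank}
For every $\xi\ne0$, the $3$-forms $D^3H(\xi)$ and $D^4H(\xi)[\xi/|\xi|]$ are good.
\end{lemma}

\begin{proof}
Write $W=D^2H(\xi)$ and $A=D^3H(\xi)$. As $D^2H$ and $D^3H$ are homogeneous of degrees $-1$ and $-2$, Euler's identity gives
\[
A[\xi]=-W,\qquad D^4H(\xi)[\xi]=-2A.
\]
By the second identity it is enough to treat $A$. By the first, $A[u]$ has rank $d-1\ge2$ when $u=\pm\xi/|\xi|$. For any other unit vector $u$, the restriction of $A[u]$ to the plane with basis $\xi,u$ has the matrix
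\[
\begin{pmatrix}A[u,\xi,\xi]&A[u,\xi,u]\\ A[u,u,\xi]&A[u,u,u]\end{pmatrix}
=\begin{pmatrix}0&-W[u,u]\\ -W[u,u]&A[u,u,u]\end{pmatrix}.
\]
This matrix is nonsingular because $W[u,u]>0$. Hence $\operatorname{rank}A[u]\ge2$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{mainproof}

It remains to smooth the counting function and insert the above estimates. All constants in this section depend only on $\cB$.

\begin{proof}[Proof of Theorem \ref{main}]
Write $\gamma=\gamma(d)\in(0,1)$. Fix an even function $\rho\in C_0^\infty(\R^d)$, supported in $\cB\cap(-\cB)$, with $\rho\ge0$ and $\int\rho=1$. Put $\rho_\varepsilon(x)=\varepsilon^{-d}\rho(x/\varepsilon)$, and let $\chi$ denote a characteristic function. By Poisson summation,
\[
N_\varepsilon(t):=\sum_{m\in\Z^d}\chi_{t\cB}*\rho_\varepsilon(m)=\mathrm{vol}(\cB)t^d+R_\varepsilon(t),
\]
where
\[
R_\varepsilon(t)=t^d\sum_{m\ne0}\hat\chi_{\cB}(tm)\hat\rho(\varepsilon m).
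\]
Convexity gives $s\cB+\varepsilon\cB=(s+\varepsilon)\cB$ for $s>0$, and therefore
\[
N_\varepsilon(t-\varepsilon)\le\#(t\cB\cap\Z^d)\le N_\varepsilon(t+\varepsilon)\qquad(0<\varepsilon<t).
\]
The theorem is trivial for $t\le2$. For $t\ge2$ we take $\varepsilon=t^{\gamma-1}$, so that $(t\pm\varepsilon)^d-t^d\lesssim t^{d-2+\gamma}$. Thus it suffices to prove that
\begin{equation}\label{goal}
R_\varepsilon(t)\lesssim t^{d-2+\gamma}\qquad\text{whenever $t\ge1$ and $\varepsilon\asymp t^{\gamma-1}$}.
\end{equation}

We use the classical expansion (\cite{Hlawka}, \cite[Corollary 7.7.15]{Hormander})
\begin{equation}\label{fourier}
\hat\chi_{\cB}(\xi)=|\xi|^{-\frac{d+1}2}\sum_\pm a_\pm(\xi)e(\mp H(\pm\xi))+O\big(|\xi|^{-\frac{d+3}2}\big)\qquad(|\xi|\ge1),
\end{equation}
in which $a_\pm$ are smooth on $\R^d\setminus\{0\}$ and positively homogeneous of degree $0$. The contribution of the error term to $R_\varepsilon(t)$ is
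\[
\lesssim t^{\frac{d-3}2}\sum_{m\ne0}|m|^{-\frac{d+1}2}|\hat\rho(\varepsilon m)|
\lesssim t^{\frac{d-3}2}\varepsilon^{-\frac{d-1}2}\lesssim t^{d-2}.
\]
After complex conjugation or the substitution $m\mapsto-m$, each of the two main terms contributes a sum
\[
S=t^{\frac{d-1}2}\sum_{m\ne0}|m|^{-\frac{d+1}2}a(m)\hat\rho(\varepsilon m)e(tH(m)),
\]
with $a$ of the same kind as $a_\pm$.

Choose a smooth $\psi$ supported in $\{1/2\le|x|\le2\}$ with $\sum_{j\ge0}\psi(2^{-j}x)=1$ for $|x|\ge1$. Let $k=3$ if $d\ge4$, and $k=4$ if $d=3$. For each $\xi$ in this annulus, Lemma \ref{rank} shows that $A=D^kH(\xi)$ satisfies the hypothesis of Proposition \ref{third} (if $d\ge4$) or Proposition \ref{fourth} (if $d=3$). With $\eta$ as provided there, $H$ is of type $(A,\eta)$ on some open ball centered at $\xi$ of radius at most $1/4$. Finitely many of these balls $\Omega_i$ cover the annulus, and we write $\psi=\sum_i\psi_i$ with $\psi_i\in C_0^\infty(\Omega_i)$.

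Since $\hat\rho$ is a Schwartz function, each derivative of
\[
G_{i,M}(x)=(1+\varepsilon M)^d\,\psi_i(x)|x|^{-\frac{d+1}2}a(x)\hat\rho(\varepsilon Mx)
\]
is bounded uniformly in $\varepsilon$ and $M$. By homogeneity,
\[
|S|\le\sum_i\sum_{M=1,2,4,\dots}(tM)^{\frac{d-1}2}(1+\varepsilon M)^{-d}E(tM,M;G_{i,M},H).
\]
We sum over $M$ by means of the bound
\[
\sum_{M=1,2,4,\dots}M^b(1+\varepsilon M)^{-d}\lesssim\varepsilon^{-b}\qquad(0<b<d).
\]

If $d\ge4$, Proposition \ref{third} gives $E\lesssim(t/M^2)^\sigma+t^{-\sigma}$. Since $\frac{d-1}2-2\sigma=\frac{(d-1)^3}{2(d+1)^2}>0$, we get
\[
S\lesssim(t/\varepsilon)^{\frac{d-1}2}\big((t\varepsilon^2)^\sigma+t^{-\sigma}\big)
\lesssim t^{(2-\gamma)\frac{d-1}2+(2\gamma-1)\sigma}.
\]
The last exponent equals $d-2+\gamma$, because
\[
\gamma=\frac{6d+2}{d^3-d^2+7d+1}=\frac{2(1-\sigma)}{d+1-4\sigma}.
\]

If $d=3$, Proposition \ref{fourth} gives $E\lesssim(t/M^3)^{3/22}+(M/t)^{3/16}$. Now $\varepsilon\asymp t^{-19/35}$, so
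\[
S\lesssim t^{25/22}\varepsilon^{-13/22}+t^{13/16}\varepsilon^{-19/16}\lesssim t^{51/35}=t^{1+\gamma}.
\]
In both cases \eqref{goal} follows, and the theorem is proved.
\end{proof}

\appendix
\section{Guo's estimate of exponential sums}

Guo deduced his exponent from a general estimate \cite[Theorem 2.6]{Guo}, which is of independent interest. It too follows from Lemma \ref{weyl} and Proposition \ref{second}. We keep the notation of Section \ref{sums} and write $(C_k)$ for the condition
\[
|\det D^2(\partial_1\partial_d^{k-1}F)|\gtrsim1\quad\text{on $\Omega$}.
\]

\begin{theorem}\label{guosum}
Let $q\ge1$ be an integer, with $q\le2$ if $d=3$, and put $Q=2^q$. Suppose that the derivatives of $G$ and $F$ of order at most $d+q+4$ are $O(1)$, and that $(C_q)$ and $(C_{q+1})$ hold. If $T\ge M^{q+2/Q-1/d-4/d^2}$, then
\[
E\lesssim\big(TM^{-q-2-1/d}\big)^{\frac{d^2}{2(Q-1)d^2+2Qd+4Q}}.
\]
The implicit constant depends only on $d$, $q$, $c_0$ and the constants in the hypotheses.
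\end{theorem}

{\it Remark:} Replacing $M$ by $\delta M$ gives the theorem in \cite{Guo}. Its conditions on individual matrix entries and its upper restriction on $T$ turn out to be unnecessary.

\begin{proof}
Lemma \ref{first} uses $d+2$ derivatives, and we shall difference at most $q+2$ times before reaching it, so the stated derivative bounds suffice. By a partition of unity we may assume that the diameter of $\Omega$ is less than a small constant. Then, for $k\ge2$ and $h=ne_d$, condition $(C_k)$ for $F$ implies $(C_{k-1})$ for $F_h$, by the integral formula for $F_h$. We may also assume $M>1$. Put
\begin{gather*}
X=M^3/T=M^x,\qquad Y=T/M=M^{2-x},\qquad Z=\min(X,Y),\\
g=1+\frac2d+\frac4{d^2},\qquad f(x)=x+\frac{d-1}{2d+1}\min(x,2-x).
\end{gather*}
The function $f$ is increasing and concave. In Steps 1 and 2, $T>0$ is arbitrary.

{\bf Step 1.} We claim that $(C_1)$ implies
\begin{align}
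E^2&\lesssim M^{-1}Y^{-d/2}&&\text{if $x\ge2$},\label{low}\\
E^2&\lesssim M^{-y}&&\text{if $x\le2$, $\ 0\le y\le1$, $\ f(x)\ge(1+\tfrac2d)y$}.\label{high}
\end{align}
Let $A$ be a value of $D^3F$ on $\Omega$, so that $F$ is of type $(A,\eta)$ with $\eta$ small. For unit vectors $u$ we have $|A[u]e_1|=|A[e_1]u|\gtrsim1$. Hence $s_1(A[u])\gtrsim1$ always, and $s_d(A[u])\gtrsim1$ for $u$ near $\pm e_1$.

Take the set $\cA$ from the proof of Proposition \ref{third}, with $v=e_1$. Apply Proposition \ref{second} with $r=1$ to the $O(K^d)$ short differences, and with $r=d$ to the long ones. The latter satisfy $E_h\lesssim(L/X)^{d/2}+(Y|h|)^{-d/2}$. The sum of $|h|^{-d/2}$ over them is $O(K^{d/2})$, since $O(RK^{d-1})$ of them have $|h|\asymp R$. So for $1\le K\le L\le M$,
\[
E^2\lesssim\frac{1+K^d\min(1,(K/Z)^{1/2})+(K/Y)^{d/2}}{LK^{d-1}}+\Big(\frac LX\Big)^{d/2}.
\]
The choice $K=1$, $L=M$ gives \eqref{low}.

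In \eqref{high} we have $0\le x\le2$, so $1\le Z\le M$. Take $K=Z^{1/(2d+1)}$ and $L=\min(M,XM^{-2y/d})$. From $(1+\frac2d)y\le f(x)\le\frac{3dx}{2d+1}$ we get $\frac{2y}d\le\frac{2dx}{2d+1}$, whence $L\ge K$. The numerator above is now $O(1)$, and $(L/X)^{d/2}\le M^{-y}$. Finally $LK^{d-1}\ge M^y$, because $XK^{d-1}=M^{f(x)}$. This proves \eqref{high}.

{\bf Step 2.} We claim that $(C_1)$ and $(C_2)$ imply
\begin{equation}\label{base}
E^2\lesssim M^{-y}+M^{-1}Y^{-d/2}\qquad\text{if $0\le y\le1$ and $x\ge gy-\tfrac1d$}.
\end{equation}
We need the numerical inequalities
\begin{align}
f(gy-\tfrac1d)&\ge(1+\tfrac2d)y&&(\tfrac9{22}\le y\le1),\label{num1}\\
f(gy-\tfrac1d+1-y)&\ge2(1+\tfrac2d)y&&(0\le y\le\tfrac9{22}).\label{num2}
\end{align}
By concavity it is enough to check the endpoints. At $y=\frac9{22}$ and $y=1$, \eqref{num1} reduces to $(d-3)(3d-10)\ge0$ and $d(d-2)^2+8\ge0$ respectively. Inequality \eqref{num2} is clear at $y=0$. At $y=\frac9{22}$ it reads $\frac{317}{231}\ge\frac{15}{11}$ if $d=3$. If $d\ge4$, its left side there is at least $f(\frac{21}{22})\ge\frac{28}{22}$ and its right side is at most $\frac{27}{22}$.

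By \eqref{low} we may assume $x\le2$. If $y\ge\frac9{22}$, then \eqref{high} applies by \eqref{num1}. It also applies if $y<\frac9{22}$ and $x\ge1$, since then $f(x)\ge1$. In the remaining case, $y<\frac9{22}$ and $x<1$, use Lemma \ref{weyl} with the shifts $ne_d$, $0\le n\le M^y$. Each $F_h$ satisfies $(C_1)$, and the parameter $x$ belonging to $E_h$ lies in $[x+1-y,2]$. By \eqref{num2} we may apply \eqref{high} to $E_h$ with $2y$ in place of $y$. Thus $E_h\lesssim M^{-y}$, and so $E^2\lesssim M^{-y}$.

{\bf Step 3.} Under the hypotheses of the theorem, define $N$ by
\[
N^{g+1-2/Q}=M^{q+2+1/d}/T.
\]
The restriction on $T$ says that $N\le M$, and the assertion is $E^Q\lesssim1/N$. We may assume $N\ge1$. For $l=1,\dots,q-1$ apply Lemma \ref{weyl} with the shifts $ne_d$, $0\le n\le N_l:=N^{2^{l-q}}$, followed by H\"older's inequality. Since $\prod_lN_l=N^{1-2/Q}$, this yields
\[
E^Q\lesssim N^{-1}+N^{2/Q-1}\sum_{0<|n_l|\le N_l}E_{n_1,\dots,n_{q-1}}^2.
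\]
(For $q=1$ the sum is just $E^2$.) Here $E_{n_1,\dots,n_{q-1}}$ has $TM^{1-q}\prod_l|n_l|$ in place of $T$, and its phase satisfies $(C_1)$ and $(C_2)$. Its parameters satisfy $X\ge N^gM^{-1/d}$ and $Y=TM^{-q}\prod_l|n_l|$. Using \eqref{base} with $M^y=N$, and then $N\le M$, we obtain
\[
E^Q\lesssim N^{-1}+N^{2/Q-1}M^{-1}(M^q/T)^{d/2}
\le N^{-1}\big(1+N^{\frac2d-\frac12-\frac{d-2}Q}\big).
\]
The last exponent is negative if $d\ge4$, and also if $d=3$ and $Q\le4$.
\end{proof}

\end{document}
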